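\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,titlesec}

\titleformat{\section}[block]{\sc\large\filcenter}{\S\thesection.}{.5em}{}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{subsec}[theorem]{\S\hspace{-0.02in}}

\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\OP{\mathbb{OP}^2}
\def\D{\mathcal{D}}
\def\cO{\mathcal{O}}
\def\F{\mathcal{F}}
\def\g{\mathfrak{g}}
\def\HH{\mathbf{H}}
\def\dd{\partial}
\def\Gr{\mathrm{Gr}}
\def\LG{\mathrm{LG}}
\def\Fr{\mathrm{Fr}}
\def\wh{\widehat}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\title{\sf Chiral Differential Operators on Hermitian Cones}
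\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study chiral differential operators (CDOs) on the punctured affine cone over an irreducible compact Hermitian symmetric space. A formula from the description of CDOs by means of a connection shows that the symmetries of the space act at negative level, provided its dimension is at least two. We then obtain an exact sequence that controls the cohomology of CDOs in terms of a smaller cone.

Solving the recursion gives a chiral Borel--Weil--Bott theorem for all such cones that carry CDOs: every cohomology group is an explicit direct sum of spectral flows of the algebra of global sections and of its contragredient. For ten-dimensional pure spinors the cohomology lies in degrees $0,3,7,10$, which settles a conjecture of Aisaka, Arroyo, Berkovits and Nekrasov. We also prove the hidden symmetry predicted by Eager, Lockhart and Sharpe: for three of the cones, the global sections are the simple affine vertex algebras $L_{-2}(\mathfrak{so}_8)$, $L_{-3}(\mathfrak{e}_6)$ and $L_{-4}(\mathfrak{e}_7)$.
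\end{abstract}

\section{Introduction}

A \emph{curved $\beta\gamma$-system} is a two-dimensional field theory of holomorphic maps into a complex manifold $X$. Its mathematical counterpart is a sheaf of vertex algebras $\D$ on $X$, called \emph{chiral differential operators} or \emph{CDOs}, and its space of states is $H^*(X,\D)$.~\cite{MSV,GMS,Nek} The Euler characteristic of this space is given by characteristic numbers related to the Witten genus. The individual groups are much harder to find, because $\D$ is only filtered by vector bundles and there is extensive cancellation among their cohomology groups. The model for a complete answer is the chiral Borel--Weil--Bott theorem of Arakawa and Malikov, which treats full flag manifolds at the critical level.~\cite{AM}

The best known example in physics is the ghost system of Berkovits' covariant superstring.~\cite{Ber,Nek} Its target is the space of \emph{pure spinors}
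\[
X=\{\lambda\in\C^{16}\setminus 0\;:\;\lambda\gamma^m\lambda=0,\ m=1,\ldots,10\}.
\]
Aisaka, Arroyo, Berkovits and Nekrasov computed its partition function up to weight five. They argued that the states lie in $H^0$ and $H^3$, and conjectured a one-to-one correspondence between these two groups.~\cite{AABN} (Since $H^{10}(X,\cO)\neq 0$, the first assertion has to be read up to Serre duals.) Quadric cones were studied as toy models in \cite{AA}. Movshev built a space of states in degrees $0$ to $3$ from the local cohomology of spaces of polynomial loops, leaving degrees $1$ and $2$ undetermined.~\cite{Mov} Eager, Lockhart and Sharpe then matched the known terms of the partition function with characters of affine $\mathfrak{e}_6$ at level $-3$. They predicted that this algebra acts on the states, and that $\mathfrak{so}_8$ and $\mathfrak{e}_7$ play the same role for the cones over $\Gr(2,4)$ and the Cayley plane.~\cite{ELS} The $\mathfrak{so}_8$ currents had been found in a Landau--Ginzburg model \cite{DG}, free field realizations of all three algebras are given in \cite{BMR}, and \cite{ELS} reports unpublished work of Movshev on the $\mathfrak{e}_6$ action. For other results on CDOs over homogeneous spaces and on their global sections, see \cite{GMS3,AFK,ADS}.

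All these targets are punctured cones over compact Hermitian symmetric spaces $Z$, and we work in that generality. We use two formulae from Cheung's description of CDOs in terms of a connection.~\cite{Che} His formula for the pairing of two vector fields can be evaluated at a zero of a symmetry. It shows that the symmetry algebra $\g$ of $Z$ acts at a \emph{negative} level when $\dim Z\geq 2$ (Proposition \ref{currents}). His formula for the operator $L_1$ leads to a duality theorem with supports (Proposition \ref{duality}). At negative level, no nonzero subquotient of $H^*(X,\D)$ is lost when the highest root current of $\g$ is inverted. After this inversion only two strata of $Z$ contribute, and they are dual to each other. Each contributes the cohomology of CDOs on the cone over a Hermitian symmetric space of smaller rank (Theorem \ref{reduction}).

We then solve the recursion. Let $V=H^0(X,\D)$, and let $\sigma$ denote spectral flow along the dilations of the cone. For Grassmannians $\Gr(m,2m)$, Lagrangian Grassmannians, the spinor varieties of $\mathfrak{so}_{4r+2}$ and the Cayley plane, $V$ is simple and
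\[
H^i(X,\D)\cong\bigoplus_u(\sigma^uV)^{\oplus a_{iu}}
\]
with multiplicities given by a product formula (Theorem \ref{first}). This determines the character of every cohomology group in all weights (Corollary \ref{characters}). For the remaining spaces there is a similar formula involving both $V$ and its contragredient (Theorem \ref{second}). The hidden symmetries of \cite{ELS} follow from the decomposition (Theorem \ref{hidden}). For pure spinors the outcome is
\[
H^0\cong L_{-3}(\mathfrak{e}_6),\qquad H^3\cong H^7\cong\sigma H^0,\qquad H^{10}\cong\sigma^2H^0
\]
and all other groups vanish (Example \ref{pure}).

Two appendices contain the vertex algebra tools, which are adapted from known constructions. The first recalls spectral flow, following Li.~\cite{Li1,Li2} The second treats the inversion of a root current, in the manner of \cite{Ada,BMR}. This is a form of the minimal Drinfeld--Sokolov reduction, whose exactness is a theorem of Arakawa.~\cite{Ara} We prove the properties we need directly. Drinfeld--Sokolov reduction and local cohomology along Schubert cells are also the tools of \cite{AM}, and Proposition \ref{duality} is modelled on the chiral Poincar\'e duality of \cite{MS}.

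\vspace{0.05in}
\noindent
{\bf Conventions.}
Varieties and sheaves are algebraic over $\C$. We write $a(z)=\sum a_{(i)}z^{-i-1}$ for the field of an element $a$ of a vertex superalgebra, $\dd$ for the translation operator and $L_0$ for the weight operator. The simple affine vertex algebra of $\g$ at level $k$ is $L_k(\g)$. The \emph{character} of a graded space is the collection of dimensions of its graded pieces.

\section{CDOs on Cones}

This section constructs CDOs on a Hermitian cone and relates their cohomology to that of a smaller cone.

\begin{subsec} \label{cones}
{\bf Hermitian cones.}
Let $Z$ be an irreducible compact Hermitian symmetric space of dimension $n$, and $\g$ the Lie algebra of its vector fields. Let $\cO(1)$ be the ample generator of the Picard group, $H$ its Chern class, and $\iota$ the index, so that $K_Z=\cO(-\iota)$. The \emph{cone} $X$ is the complement of the zero section in $\cO(-1)$. A tensor on $X$ has \emph{charge} $j$ if it is homogeneous of degree $j$ under dilations. There is a nowhere vanishing volume form on $X$, of charge $\iota$.

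Fix Cartan and Borel subalgebras of $\g$. Let $\theta$ be the highest root, normalize the invariant form by $(\theta|\theta)=2$, and let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple for $\theta$. The eigenspaces of $h$ are $\g_{-2},\ldots,\g_2$, with $\g_2=\C e$. The index $\iota$ equals the dual Coxeter number, so $\dim\g_1=2\iota-4$.

The torus fixed points of $Z$ are labelled by the extremal weights $\mu$ of the $\g$-module $R=H^0(Z,\cO(1))$. These satisfy $(\mu|\alpha)\in\{0,\pm1\}$ for every root $\alpha$. Let $\lambda_\mu\in R$ have weight $\mu$, and put
\[
O_\mu=\{\lambda_\mu\neq0\}\subset Z,\qquad \Phi_\mu=\{\alpha:(\mu|\alpha)=1\}.
\]
The chart $O_\mu$ is an affine space with coordinates
\[
x^\alpha=(e_{-\alpha}\lambda_\mu)/\lambda_\mu,\qquad\alpha\in\Phi_\mu .
\]
Together with $\lambda_\mu$ they are coordinates on the part of $X$ over $O_\mu$, in which the suitably normalized root vector $e_\alpha$ acts as $\dd/\dd x^\alpha$. The Schubert cell $C_\mu\subset O_\mu$ is given by $x^\alpha=0$ for $\alpha<0$, and the opposite cell $C^\mu$ by $x^\alpha=0$ for $\alpha>0$.
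\end{subsec}

\begin{subsec} \label{sheaves}
{\bf Sheaves of CDOs.}
A sheaf of CDOs is a sheaf of vertex algebras that is locally isomorphic to the $\beta\gamma$-system of a coordinate chart. On $X$ we always require equivariance under dilations. Taking the direct image, we regard it as a sheaf on $Z$
\[
\D=\bigoplus_{l\geq0,\;j\in\mathbb{Z}}\D_{l,j}
\]
graded by weight $l$ and charge $j$. We have $\D_{0,j}=\cO(j)$, and the weight one part is an extension of the vector fields on $X$ by the $1$-forms. Each $\D_{l,j}$ has a finite filtration by vector bundles \cite[\S A.9]{Che}, with
\begin{equation} \label{gr}
\sum_l q^l\,\mathrm{gr}\,\D_{l,j}=\cO(j)\otimes\bigotimes_{a\geq1}\Sym_{q^a}(T_Z\oplus\Omega^1_Z\oplus\cO^2).
\end{equation}
The cup product makes $\HH=H^*(Z,\D)$ a vertex superalgebra, and its pieces $\HH^i_{l,j}$ are finite-dimensional. We put $V=\HH^0$.
\end{subsec}

\begin{prop} \label{existence}
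The cone $X$ carries a sheaf of CDOs if and only if $ch_2(Z)\in\C H^2$. Such a sheaf has no nontrivial automorphisms over the identity of $X$. It is unique up to isomorphism if $n\geq2$, and for $Z=\PP^1$ the isomorphism classes form a torsor over $\C$.
\end{prop}

\begin{proof}
By \cite{GMS}, automorphisms, isomorphism classes and the obstruction to existence are governed by the hypercohomology of $\Omega^2_X\to\Omega^{3,\mathrm{cl}}_X$ in degrees $0$, $1$ and $2$. The obstruction maps to a nonzero multiple of $ch_2(T_X)$ in $H^2(\Omega^2_X)$. For equivariant sheaves one uses homogeneous charts, and only the sheaves $\Omega^p_0$ of forms of charge $0$ occur. The complex is a canonical truncation of $\Omega^2_0\to\Omega^3_0\to\cdots$, so its hypercohomology agrees with that of the latter in degrees $0,1$ and injects into it in degree $2$.

In the exact sequence $0\to\Omega^p_Z\to\Omega^p_0\to\Omega^{p-1}_Z\to0$ the connecting map is multiplication by $H$. All cohomology classes on $Z$ have type $(p,p)$, and $b_2(Z)=1$. Hence
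\begin{equation} \label{hodge}
H^q(Z,\Omega^p_0)=0\qquad\text{for }p\geq1,\ p+q\leq4
\end{equation}
with two exceptions: $H^2(\Omega^2_0)=H^4(Z;\C)/\C H^2$, and $H^1(\Omega^2_0)=\C$ if $n=1$. The proposition follows.
\end{proof}

The condition holds whenever $b_4(Z)\leq1$. The only other spaces are the Grassmannians $\Gr(a,N)$ with $2\leq a\leq N-2$. There $ch_2(Z)=(N-2a)\,ch_2(\mathcal{S})+H^2$, where $\mathcal{S}$ is the tautological bundle, so the condition is $N=2a$.

\vspace{0.05in}
{\it Preparation.}
We use two formulae from \cite[Theorem 2.8]{Che}. They are local identities between differential expressions, so they apply to an algebraic torsion-free connection $\nabla$ on an affine open subset of $X$. First, there is a lifting of vector fields to CDOs for which
\begin{equation} \label{pairing}
\xi_{(1)}\xi=-\Tr(\nabla\xi\cdot\nabla\xi).
\end{equation}
Second, conformal structures correspond to $1$-forms $\omega$ such that $d\omega$ is the trace of the curvature, and each is characterized by $L_1\xi=\Tr\nabla\xi-\omega(\xi)$. If $\omega$ is defined by $\nabla\mathrm{vol}=-\omega\otimes\mathrm{vol}$, the latter formula reads
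\begin{equation} \label{div}
L_1\xi=\mathrm{div}\,\xi .
\end{equation}
This does not involve $\nabla$. Therefore the volume form of $X$ gives a global conformal vector, for which $L_1$ satisfies (\ref{div}) and vanishes on $1$-forms.

\begin{prop} \label{currents}
Let $\D$ be a sheaf of CDOs on $X$.

(a) We have $V_{1,0}=\g\oplus\C J$, where $J$ lifts the Euler vector field. The zero mode $J_0$ is the charge operator, and $L_1J=\iota$.

(b) The currents of $\g$ commute with $J$. Their level $k$ and the number $\nu=-J_{(1)}J$ satisfy
\begin{equation} \label{level}
k(\xi|\xi)-\nu\,\mu(\xi)^2=-\sum_{\alpha\in\Phi_\mu}\alpha(\xi)^2
\end{equation}
for all $\xi$ in the Cartan subalgebra.

(c) If $Z=\PP^1$, the isomorphism class of $\D$ is determined by $\nu$.
\end{prop}

\begin{proof}
(a) By (\ref{hodge}) with $p=1$, every vector field of charge $0$ has a unique lifting to $V_{1,0}$. Two graded derivations of $\D$ that agree on functions differ by a closed $2$-form of charge $0$, and so coincide. This identifies $J_0$. The last claim is (\ref{div}).

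(b) By uniqueness the liftings form a Lie algebra under the $(0)$-product. The $(1)$-product is an invariant form on it with values in $V_{0,0}=\C$, so $\g$ is orthogonal to $J$. The vector field $v=\xi-\mu(\xi)J$ vanishes on the fibre over the fixed point $\mu$. Its global lifting differs locally from the one in (\ref{pairing}) by a $1$-form $\beta$, so the left side of (\ref{level}) equals $-\Tr(\nabla v\cdot\nabla v)+2\beta(v)$. Now evaluate at a zero of $v$.

(c) Let $\lambda_1,\lambda_2$ be the coordinates of $X=\C^2\setminus0$. The torsor structure changes the gluing of the two charts by $s\,d\log\lambda_1\wedge d\log\lambda_2$, $s\in\C$. This adds $\pm\frac{s}{2}\,d\log\lambda_i$ to $J$ on the $i$-th chart, and so changes $\nu$ by $\mp s$.
\end{proof}

The spaces that satisfy the condition of Proposition \ref{existence} are listed below, with $k$ and $\nu$ computed from (\ref{level}). Here $\Gr_m=\Gr(m,2m)$, while $\LG_m$ is the Lagrangian Grassmannian, $S_m$ the spinor variety, $Q^m$ the quadric, $\OP$ the Cayley plane and $\Fr$ the Freudenthal variety. The last column is explained in \S\ref{smaller}.
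\begin{equation} \label{table}
\begin{array}{l|c|c|c|c|l}
Z&\g&\iota&k&\nu&Z'\\ \hline
\PP^1&\mathfrak{sl}_2&2&\nu/2-2&\text{any}&\text{point}\\
\PP^m,\ m\geq2&\mathfrak{sl}_{m+1}&m+1&-1&m+1&\text{point}\\
\Gr_m,\ m\geq2&\mathfrak{sl}_{2m}&2m&-m&2&\Gr_{m-1}\\
\LG_m,\ m\geq2&\mathfrak{sp}_{2m}&m+1&-m/2-1&1&\LG_{m-1}\\
S_m,\ m\geq4&\mathfrak{so}_{2m}&2m-2&2-m&4&S_{m-2}\\
Q^m,\ m\geq5&\mathfrak{so}_{m+2}&m&-2&m-2&\PP^1\\
\OP&\mathfrak{e}_6&12&-4&6&\PP^5\\
\Fr&\mathfrak{e}_7&18&-6&8&Q^{10}
\end{array}
\end{equation}
We have $Q^3=\LG_2$, $Q^4=\Gr_2$, $Q^6=S_4$ and $S_3=\PP^3$. The symbols $\Gr_1$, $\LG_1$, $S_2$ stand for $\PP^1$ with $\nu=2,1,4$ respectively.

\vspace{0.05in}
{\it Remark.}
Since $\D$ is determined up to unique isomorphism by $Z$ and $\nu$, the simply connected group of $\g$ acts on it. We will use an element $w$ in the $SL_2$ of $\theta$ that sends $h$ to $-h$. It fixes $J$, the conformal vector, and the centralizer of $(e,h,f)$ in $\g$.

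\begin{subsec} \label{cells}
{\bf Cohomology with supports in a cell.}
The currents $e_\alpha$, $\alpha\in\Phi_\mu$, commute with each other and with $J$ and $\lambda_\mu$. Hence $\D(O_\mu)$ is the tensor product of the $\beta\gamma$-systems $(e_\alpha,x^\alpha)$ and the vertex algebra generated by $\lambda_\mu^{\pm1}$ and $J$. The cohomology $W_\mu=H^*_{C_\mu}(O_\mu,\D)$ is concentrated in degree $\mathrm{codim}\,C_\mu$, and is a simple $\D(O_\mu)$-module. A basis of its charge $j$ part is obtained from the class $\lambda_\mu^j/\prod_{\alpha<0}x^\alpha$ by applying ordered monomials in
\begin{equation} \label{oscillators}
x^\alpha_{(-1)}\ (\alpha>0),\quad e_{\alpha\,(0)}\ (\alpha<0),\quad
x^\alpha_{(-a-1)},\quad e_{\alpha\,(-a)},\quad J_{(-a)},\quad(\lambda_\mu^{-1}\dd\lambda_\mu)_{(-a)}
\end{equation}
where $\alpha\in\Phi_\mu$ and $a\geq1$. None of these operators lowers $\Delta=L_0-h_{(0)}/2$. Thus $W_\mu$ is admissible in the sense of Definition \ref{admissible}, and its joint eigenspaces for charge, weight and the torus are finite-dimensional. By the long exact sequences, the same holds for cohomology with supports in any locally closed union of cells, and in particular for $\HH$.
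\end{subsec}

{\it Preparation.}
For a closed union of cells $A\subset Z$, let $A^\circ$ be the union of the opposite cells with the same labels. It is an open neighbourhood of $A$. Define a pairing of sheaves $\D_{l,j}\times\D_{l,-\iota-j}\to K_Z$ by
\[
B(a,b)=(-1)^l\sum_{i\geq0}\frac{1}{i!}(L_1^ia)_{(2l-1-i)}b .
\]
With the cup product and the trace $\tau:H^n_A(Z,K_Z)\to H^n(Z,K_Z)=\C$, it gives a pairing
\begin{equation} \label{serre}
H^{n-i}(A^\circ,\D)\times H^i_A(Z,\D)\to\C .
\end{equation}
A pairing of modules is called \emph{invariant} if the adjoint of $Y(a,z)$ is $Y(e^{zL_1}(-z^{-2})^{L_0}a,z^{-1})$, up to the Koszul sign.

\begin{prop} \label{duality}
The pairing (\ref{serre}) is $\HH$-invariant. It is perfect between pieces of equal weight, opposite torus weights, and charges $j$ and $-\iota-j$. In particular, every nonzero graded ideal of $\HH$ meets $\HH^n$.
\end{prop}

\begin{proof}
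By (\ref{div}), the map $L_1:\D_{1,-\iota}\to K_Z$ factors through $d:\Omega^{n-1}_Z\to K_Z$. Therefore $\tau L_1=0$, which says that $\tau$ is a translation invariant vector in the contragredient of $H^*_A(Z,\D)$. By \cite{Li1} (see Lemma \ref{flow}a with $u=0$), such a vector defines a homomorphism of modules from $H^*(A^\circ,\D)$ to the contragredient. This homomorphism is (\ref{serre}), so the pairing is invariant.

To prove that it is perfect, write $A=A_1\sqcup C_\mu$ with $A_1$ closed and use induction. Then $A^\circ=A_1^\circ\sqcup C^\mu$, with $C^\mu$ closed in $A^\circ$. Put $W^\mu=H^*_{C^\mu}(O_\mu,\D)$. The long exact sequences
\begin{gather*}
\cdots\to H^*_{A_1}(Z,\D)\to H^*_A(Z,\D)\to W_\mu\to\cdots\\
\cdots\leftarrow H^*(A_1^\circ,\D)\leftarrow H^*(A^\circ,\D)\leftarrow W^\mu\leftarrow\cdots
\end{gather*}
are paired term by term, the last terms through cohomology with supports in the point $C_\mu\cap C^\mu=\{\mu\}$. Corresponding maps are adjoint up to sign. For the connecting maps this holds because the two products differ by the coboundary of a class supported on $C_\mu\setminus\{\mu\}$, which has trace zero.

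By the five lemma it remains to treat $W^\mu\times W_\mu$. Apply the first paragraph to the vertex superalgebra $\D(O_\mu)\oplus W^\mu\oplus W_\mu\oplus H^n_{\{\mu\}}(\D)$, whose only nonzero products are the module structures and the cup product between the two middle terms. This shows that the pairing is $\D(O_\mu)$-invariant. In weight zero it is the residue pairing, so it is nonzero. As both modules are simple, it is perfect. The last assertion follows from the case $A=Z$.
\end{proof}

\begin{subsec} \label{smaller}
{\bf The smaller cone.}
Sort the cells according to the value of $(\mu|\theta)$. If $(\mu|\theta)=1$, then $\Phi_\mu$ contains $\theta$, no root with $(\alpha|\theta)<0$, and exactly one member of each pair $\{\alpha,\theta-\alpha\}$ of roots of $\g_1$. The union $U$ of these cells is also the union of the corresponding charts $O_\mu$. The flow of $h$ retracts it onto a component $Z'$ of the fixed locus. The retraction $p:U\to Z'$ forgets the coordinates with $(\alpha|\theta)>0$, whose number is
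\[
c=\iota-1 .
\]
The cells with $(\mu|\theta)=-1$ fill the closed subvariety $Y=wZ'$, of codimension $c$, and $Y^\circ=wU$.

The variety $Z'$ is the highest weight orbit in the projectivized top eigenspace of $h$, and is given in (\ref{table}). The part of $X$ over it is its own cone $X'$. We mark with a prime all objects attached to $Z'$. Its symmetry algebra $\g'$ is an ideal in the centralizer of $(e,h,f)$. If $Z$ is not a projective space, the table shows that
\begin{equation} \label{numerics}
\iota'=\iota-\nu,\qquad c\geq2,\qquad k\leq-1 .
\end{equation}

We now apply the exact functor $\Red$ of Appendix \S\ref{app.red}. Reduced modules will be graded by charge, by the torus of $\g'$, and by the \emph{reduced weight} $L_0'=L_0+J_0/2$. By (\ref{numerics}), spectral flow acts on $L'_0$ by formula (\ref{flowed}) with $\iota'$ in place of $\iota$.
\end{subsec}

\begin{theorem} \label{reduction}
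Let $M=H^*_Y(Z,\D)$.

(a) There is a sheaf of CDOs $\D'$ on $X'$, with $J'=J$ and weight operator $L'_0$, such that $\Red H^*(U,\D)\cong\HH'$ as vertex superalgebras. In particular $\nu'=\nu$.

(b) We have $M^i=0$ for $i<c$, and there is an exact sequence of $\Red V$-modules
\begin{equation} \label{les}
\cdots\to\Red M^i\to\Red\HH^i\xrightarrow{\ \mathrm{res}\ }\HH'^{\,i}\xrightarrow{\ \delta\ }\Red M^{i+1}\to\cdots
\end{equation}
in which $\mathrm{res}$ is a homomorphism of vertex superalgebras.

(c) If $Z$ is not a projective space, $\Red M^{c+i}$ has the same character as $\sigma\HH'^{\,i}$.

(d) Let $C_\mu$ be the open cell of $Y$ and $\lambda=\lambda_{\mu+\theta}$. On the charge $j$ part of the localization $\wh{M}^c$ we have $\Delta\geq(j+\iota)/2$, and $\lambda_{(-2)}$ is injective on the subspace where equality holds.
\end{theorem}

\begin{proof}
(a) For $O\subset Z'$ open, $\D(p^{-1}O)$ is admissible. Put $\D'(O)=\Red\D(p^{-1}O)$. This is a sheaf, because $\Red$ is exact and $Z'$ is noetherian.

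Suppose $O$ is affine and contained in $O_\mu$, where $(\mu|\theta)=1$. Write $y=x^\theta$, and write $(b_i,u^i)$ for the pairs $(e_\alpha,x^\alpha)$ with $(\alpha|\theta)=1$. Then $\D(p^{-1}O)$ is the tensor product of the $\beta\gamma$-systems $(e,y)$ and $(b_i,u^i)$ with an algebra $\D^0$ of CDOs on the part of $X'$ over $O$. Complete the $b_i$ to a basis of $\g_1$ by root vectors $\ell^i$ with $[b_j,\ell^i]=\delta^i_je$. Functions and $1$-forms of charge $0$ on this chart have $h$-weight at most $0$, whereas $\ell^i$ has $h$-weight $1$. It follows that
\[
\ell^i=u^ie+\sum_jA^{ij}b_j
\]
for some functions $A^{ij}$ on $O$. The relation $[\ell^i,\ell^j]=0$ gives $A^{ij}=A^{ji}$.

In the localization, the zero mode of $\frac12\sum A^{ij}b_ib_je^{-1}$ is a locally nilpotent derivation. Its exponential $\psi$ fixes $e$, $b_i$, $J$ and the functions on $X'$, and sends $u^i$ to $\ell^ie^{-1}$. Let $\mathcal{E}$ be the commutative vertex algebra generated by $e^{\pm1/2}$. The commutant of $\g_1\oplus\g_2$ is then $\psi(\mathcal{E}\otimes\D^0)$. By Lemma \ref{fock} it is also $\mathcal{E}\otimes\D'(O)$. Setting $e^{1/2}=1$ gives
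\[
\D'(O)\cong\D^0 .
\]
This isomorphism fixes $J$, and takes $L'_0$ to the weight operator because $h$ acts on $\D^0$ as $J_0$. A function $\phi$ of charge $j$ on $X'$ corresponds to $(p^*\phi)e^{-j/2}$, independently of the chart. So $\D'$ is a sheaf of CDOs on $X'$. The action of $\g'$ on it agrees with that of its own currents, as in the proof of Proposition \ref{currents}a. Since $p$ is affine, localizing a \v{C}ech complex gives $\wh{H^*(U,\D)}=\F\otimes\HH'$, compatibly with cup products.

(b) The vanishing follows from (\ref{gr}). For the exact sequence it suffices to show that $\wh{W}_\mu=0$ when $(\mu|\theta)=0$. Choose $\rho$ in the Cartan subalgebra with $\theta(\rho)=1$ and $\alpha(\rho)>0$ for all positive roots, and grade $W_\mu$ by $L_0-\rho_{(0)}$. As $\pm\theta\notin\Phi_\mu$, the operators (\ref{oscillators}) all have strictly positive degree, so the graded pieces are finite-dimensional in each charge. The operator $e_{(-1)}$ has degree $0$ and raises $L_0$. Hence it is locally nilpotent, as required.

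(c) A piece of $H^*(U,\D)$ with fixed charge, weight and $h$-weight is finite-dimensional, being the cohomology of a sheaf on $Z'$ with a finite filtration by vector bundles. Apply Proposition \ref{duality} to $A=Y$, and then apply $w$. The charge $j$ part of $M^{c+i}$ and the charge $-\iota-j$ part of $H^{n-c-i}(U,\D)$ are seen to have the same character for $L_0$, $h$ and the torus of $\g'$, after a sign change in the last grading. By Lemma \ref{strings} the same holds for their reductions. Hence the piece of $\Red M^{c+i}$ with charge $j$ and reduced weight $l$ has the character of the dual of
\[
\HH'^{\,n'-i}_{\,l-j-\iota/2,\;-\iota-j}.
\]
By Proposition \ref{duality} for $Z'$ and by (\ref{numerics}), this dual is $\HH'^{\,i}_{\,l-j-\iota/2,\;j+\nu}$. Spectral flow moves it to weight $l$ and charge $j$.

(d) The other cells of $Y$ have codimension greater than $c$, so $M^c\subset W_\mu$. The generating class of charge $j$ in \S\ref{cells} has weight $0$ and $h$-weight $-j-\iota$, which gives the inequality. Put $y=x^{-\theta}$. The only operators in (\ref{oscillators}) that preserve $\Delta$ are $y_{(-2)}$ and the $x^\alpha_{(-1)}$ with $\alpha>0$. On the span of the monomials in these, the mode $\lambda_{(-2)}$ of $\lambda=\lambda_\mu y$ acts as multiplication by $\lambda_\mu\,y_{(-2)}$. This is injective and commutes with $e_{(-1)}$, so it remains injective after localization.
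\end{proof}

\section{A Chiral Borel--Weil--Bott Theorem}

We now determine $\HH$ by induction along the last column of (\ref{table}). Spectral flow $\sigma$ and flow elements are defined in Appendix \S\ref{app.flow}. The spaces fall into two classes, according to where the induction ends.

\begin{theorem} \label{first}
Let $Z$ be one of the spaces below. Then $V$ is simple, and there are isomorphisms of $V$-modules
\[
\HH^i\cong\bigoplus_u(\sigma^uV)^{\oplus a_{iu}}
\]
where $F_Z(t,s)=\sum a_{iu}t^is^u$ is given by
\[
\begin{array}{l|l}
\PP^m\ (\nu=m+1)&1+t^ms\\[2pt]
\Gr_m&\prod_{a=1}^m(1+t^{2a-1}s)\\[2pt]
S_{2r+1}&\prod_{a=1}^r(1+t^{4a-1}s)\\[2pt]
\OP&(1+t^5s)(1+t^{11}s)\\[2pt]
\LG_{2r-1}&\prod_{a=1}^r(1+t^{4a-3}s^2)\\[2pt]
\LG_{2r}&(1+t^{2r}s)\prod_{a=1}^r(1+t^{4a-3}s^2)
\end{array}
\]
\end{theorem}

{\it Remark.}
In each case $F_Z$ has degree $\iota/\nu$ in $s$, so the theorem gives $\HH^n\cong\sigma^{\iota/\nu}V$. Weights in $\HH$ are non-negative, so by (\ref{flowed}) it also gives
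\begin{equation} \label{wedge}
V_{l,j}\neq0\quad\Longrightarrow\quad l\geq0\ \text{ and }\ l+\iota j/\nu\geq0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{first}]
For $\PP^m$ with $\nu=m+1$, Propositions \ref{existence} and \ref{currents}c identify $\D$ with the standard $\beta\gamma$-system on $\C^{m+1}\setminus0$. Then $V$ is the $\beta\gamma$-system of rank $m+1$. The only other cohomology is $\HH^m$, the module supported at the origin, and this is $\sigma V$. The induction has one more starting point.

\begin{lemma} \label{base}
The theorem holds for $\LG_1$.
\end{lemma}

\begin{proof}
Here $\iota=2$, $\nu=1$ and $k=-3/2$. The sequence (\ref{les}) reads
\[
0\to\Red V\to\Pi\xrightarrow{\ \delta\ }\Red M^1\to\Red\HH^1\to0
\]
where $\Pi$ is generated by $J$ and $\gamma^{\pm1}$, with $\gamma=\lambda e^{-1/2}\in\Red V$. By Proposition \ref{duality} and Lemma \ref{strings}, the two lowest eigenvalues of $L_0$ on the charge $j$ part of $\Red M^1$ are $j/2+1$ and $j/2+2$, with multiplicities $1$ and $2$. Let $\eta_j$ span the lowest eigenspace. For reasons of weight $\gamma_{(i)}\eta_j=0$ when $i\geq-1$, so Theorem \ref{reduction}d gives $\gamma_{(-2)}\eta_j\neq0$.

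Put $\eta=\eta_{-1}$. The pair of operators $(J_{(1)},\gamma_{(-1)})$ sends
\[
J_{(-1)}\eta\mapsto(-\eta,-\gamma_{(-2)}\eta),\qquad
\gamma_{(-3)}\eta_{-2}\mapsto(\gamma_{(-2)}\eta_{-2},0)
\]
and so is injective on the second eigenspace of charge $-1$. It takes the same value on $\dd\eta$ and $J_{(-1)}\eta$. Therefore $\eta$ is a flow element of order $1$.

Since $\delta(\gamma^{-1})\in\C\eta$, the element $\beta=J_{(-1)}\gamma^{-1}-\dd\gamma^{-1}$ lies in $\ker\delta=\Red V$. As $\nu=1$, the algebra $\Pi$ is the standard $\beta\gamma$-system on $\C^*$ with $J=\beta\gamma$, and this $\beta$ is its momentum. The quotient of $\Pi$ by the subalgebra $\langle\beta,\gamma\rangle$ is a simple $\langle\beta,\gamma\rangle$-module, so $\Red V$ is either $\langle\beta,\gamma\rangle$ or $\Pi$. In the second case $\delta=0$, and Lemma \ref{negative}b produces a nonzero flow element of order $1$ in $\HH^1$. Its weight would be $1/2$, which is impossible.

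Thus $\Red V$ is simple, and so is $V$ by Lemma \ref{negative}a. By Proposition \ref{duality}, $\HH^1$ is the contragredient of $V$, and so is simple too. Its $\g$-invariants of charge $-2$ are one-dimensional in each of the weights $0$ and $1$, by Proposition \ref{currents}a. Lemma \ref{flow} now gives a nonzero homomorphism $\sigma^2V\to\HH^1$.
\end{proof}

\noindent
{\it Proof of Theorem \ref{first} continued.}
Suppose that $Z$ is not a projective space and that the theorem holds for $Z'$. Since $c\geq2$, the sequence (\ref{les}) gives $\Red V=V'$. For an ideal $\mathfrak{a}\subset V$, either $\Red\mathfrak{a}$ or $\Red(V/\mathfrak{a})$ therefore vanishes. By Lemma \ref{negative}a, $V$ is simple.

\begin{lemma} \label{recognition}
Let $N$ be an admissible $V$-module. If $\Red N$ has the character of a finite sum $\bigoplus_u(\sigma^uV')^{\oplus a_u}$, then it is isomorphic to that sum, and each summand is generated by a flow element. The modules $\sigma^uV'$ are pairwise non-isomorphic.
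\end{lemma}

\begin{proof}
Let $P_u$ be the bidegree of the generator of $\sigma^uV'$, namely charge $-u\nu$ and weight $u(\iota'-u\nu)/2$. In $\sigma^vV'$ this bidegree corresponds to the bidegree $P_b$ of $V'$, where $b=u-v$. If $b\neq0$, one of the two quantities in (\ref{wedge}) takes the value
\[
-|b|(\iota'+|b|\nu)/2<-1
\]
at $P_b$. So in charge $-u\nu$, and up to one unit of weight above $P_u$, only the summands $\sigma^uV'$ contribute to the character. This proves the last claim.

It also shows that in this charge $\Red N$ vanishes below $P_u$, and that its piece $N_u$ of bidegree $P_u$ is a trivial $\g'$-module of dimension $a_u$. By Proposition \ref{currents}a, the $\g'$-invariants one unit of weight higher have dimension $a_u$ as well. By Lemma \ref{flow}, $N_u$ consists of flow elements, and we obtain a homomorphism
\[
\bigoplus_u\sigma^uV'\otimes N_u\to\Red N .
\]
Its source is semisimple, so a nonzero kernel would contain a nonzero vector of some bidegree $P_u$. There the map is bijective. Hence it is injective, and it is surjective because the characters agree.
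\end{proof}

\noindent
{\it Proof of Theorem \ref{first} continued.}
By Theorem \ref{reduction}c and the lemma, $\Red M$ is a sum of spectral flows of $V'$ with generating polynomial $t^cs\,F_{Z'}$. The kernel and cokernel of $\delta$ are then also sums of spectral flows, and the lemma applies to each $\Red\HH^i$. By Lemma \ref{negative}b the generating flow elements lie in $\HH^i$. They define a homomorphism from a sum of modules $\sigma^uV$ to $\HH^i$ that becomes bijective after reduction. By Lemma \ref{negative}a it is bijective.

It remains to find the multiplicities. The map $\delta$ preserves the order $u$ and raises the degree $i$ by one. For $\Gr_m$, $S_{2r+1}$ and $\OP$, every monomial $t^is^u$ of $F_{Z'}$ or of $t^cs\,F_{Z'}$ has $i\equiv u\bmod2$. For $\LG_m$ with $m$ even, the first polynomial is even in $s$ and the second is odd. In all these cases $\delta=0$, so that
\[
F_Z=(1+t^cs)F_{Z'} .
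\]
Finally let $Z=\LG_m$ with $m\geq3$ odd, so that $c=m$ and $F_{Z'}=(1+t^{m-1}s)F_{\LG_{m-2}}$. A flow element of odd order $u$ has weight $u(m+1-u)/2\notin\mathbb{Z}$, so $F_Z$ is even in $s$. The even parts of $F_{Z'}$ and $t^ms\,F_{Z'}$ are $F_{\LG_{m-2}}$ and $t^{2m-1}s^2F_{\LG_{m-2}}$. Every monomial $t^is^{2u}$ of either has $i\equiv u\bmod2$, so $\delta$ vanishes in even order. Hence
\[
F_Z=(1+t^{2m-1}s^2)F_{\LG_{m-2}} .\qedhere
\]
\end{proof}

\begin{theorem} \label{second}
Let $Z$ be one of the remaining spaces, and define a set $I$ of integers by
\[
\begin{array}{l|l}
Q^m,\ m\geq5&\{m-1\}\\[2pt]
S_{2r},\ r\geq2&\{5,9,\ldots,4r-3\}\\[2pt]
\Fr&\{9,17\}
\end{array}
\]
Then there are flow elements $\eta_d\in\HH^d$, $d\in I$, of order $1$, such that the compositions of the maps $m_{\eta_d}$ define isomorphisms of $V$-modules
\[
\HH^i\cong\bigoplus_{S\subset I,\ \sum S=i}\sigma^{|S|}V\ \oplus\bigoplus_{S\subset I,\ \sum S=i-1}\sigma^{|S|}\HH^1 .
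\]
Moreover, $\HH^1$ is the contragredient of $\sigma^{|I|}V$.
\end{theorem}

\begin{proof}
The last claim follows from the case $i=n-1$ and Proposition \ref{duality}. The main claim holds trivially for $\PP^1$ with $I=\emptyset$, so we may assume it for $Z'$. We have $I=I'\cup\{c\}$, and $1$ and all elements of $I'$ are at most $c-2$.

By Theorem \ref{reduction}b, $\mathrm{res}$ is bijective in degrees at most $c-2$. By induction these degrees generate the vertex superalgebra $\HH'$. Hence $\mathrm{res}$ is surjective, and (\ref{les}) becomes
\begin{equation} \label{ses}
0\to\Red M\to\Red\HH\to\HH'\to0 .
\end{equation}
The flow elements of $\HH'$ indexed by $I'$ lift uniquely to flow elements $\eta_d\in\Red\HH$. Let $K$ be the sum of the images of $\Red(\HH^0\oplus\HH^1)$ under the compositions indexed by the subsets of $I'$. By induction this sum is direct and $\mathrm{res}$ maps it bijectively onto $\HH'$. Thus $\Red\HH=K\oplus\Red M$.

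By Theorem \ref{reduction}c, $\Red M^c$ has the character of $\sigma V'$. So Proposition \ref{currents}a and Lemma \ref{flow}b provide a nonzero flow element $\eta\in\Red M^c$ of order $1$.

\begin{lemma} \label{cyclic}
We have $m_\eta(\Red\HH)=\Red M$.
\end{lemma}

\begin{proof}
First consider $m_\eta:\sigma V'\to\Red M^c$. Its kernel is an ideal of $V'$. Let $\lambda$ be as in Theorem \ref{reduction}d and $\gamma=\lambda e^{-1/2}\in V'$. By (\ref{gr}), inverting $\gamma_{(-1)}$ on $V'$ yields the sections of $\D'$ on the chart $\gamma\neq0$, which form a simple vertex algebra. Therefore every nonzero ideal of $V'$ contains a power $\gamma^a$. If $m_\eta(\gamma^a)=0$, then in $\wh{M}^c$ we have
\[
(\lambda_{(-2)})^a\eta=m_\eta(\lambda^a)=0 .
\]
But $\eta$ has charge $-\nu$ and $\Delta=(\iota-\nu)/2$, so this contradicts Theorem \ref{reduction}d. Hence $m_\eta$ is injective on $V'$, and $m_\eta(V')=\Red M^c$ by comparison of characters.

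Now let $N\subset M$ be the $\HH$-submodule generated by $M^c$. It suffices to prove that $\Red(M/N)=0$. Let $N^\perp\subset H^*(wU,\D)$ be its annihilator under (\ref{serre}), and put $P=w^{-1}N^\perp$. This is a graded $\HH$-submodule of $H^*(U,\D)$ that vanishes in degree $n-c=n'$. As $\mathrm{res}$ is surjective, $\Red P$ is a graded ideal of $\HH'$. It does not meet $\HH'^{\,n'}$, so it is zero by Proposition \ref{duality}. Since $M/N$ is the graded dual of $N^\perp$, Lemma \ref{strings} gives $\Red(M/N)=0$.
\end{proof}

\noindent
{\it Proof of Theorem \ref{second} continued.}
In all three cases $c+\nu$ is odd, so $m_\eta^2=0$ by Lemma \ref{flow}c. Using Lemma \ref{cyclic} twice, we get
\[
\Red M=m_\eta(K)+m_\eta(\Red M)=m_\eta(K).
\]
By Theorem \ref{reduction}c, $\sigma K$ and $\Red M$ have the same character after a shift of degree by $c$. Hence $m_\eta:K\to\Red M$ is bijective. Put $\eta_c=\eta$. By Lemma \ref{negative}b all the $\eta_d$ lie in $\HH$, so the map in the theorem is defined. We have shown that its reduction is bijective, and Lemma \ref{negative}a completes the proof.
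\end{proof}

{\it Preparation.}
By (\ref{gr}) and the Hirzebruch--Riemann--Roch Theorem, as in \cite[Theorem 3.10]{Che}, the Euler characteristic of $\HH$ in charge $j$ is the twisted Witten genus
\[
\chi_j(q)=\prod_{a\geq1}\frac{1}{(1-q^a)^2}\int_Z\mathrm{Td}(Z)\,e^{jH}\,ch\bigg(\bigotimes_{a\geq1}\Sym_{q^a}(T_Z\oplus\Omega^1_Z)\bigg).
\]

\begin{corollary} \label{characters}
For $Z$ as in Theorem \ref{first}, write $1/F_Z(-1,s)=\sum_{u\geq0}c_us^u$. Then
\[
\sum_l\dim V_{l,j}\,q^l=\sum_{u\geq0}c_u\,q^{\,uj+u(\iota+u\nu)/2}\,\chi_{j+u\nu}(q).
\]
\end{corollary}

\begin{proof}
Let $\sigma$ act on characters by (\ref{flowed}). The theorem says that $F_Z(-1,\sigma)$ takes the character of $V$ to the Euler characteristic. The operator $\sigma^u$ carries charge $j+u\nu$ to charge $j$ and multiplies by the displayed power of $q$. This exponent tends to infinity with $u$, so $F_Z(-1,\sigma)$ may be inverted as a power series.
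\end{proof}

{\it Remark.}
For the spaces of Theorem \ref{second}, the same argument gives only the difference of the characters of $\HH^0$ and $\HH^1$.

\begin{theorem} \label{hidden}
For $Z=\Gr_2$, $S_5$ and $\OP$, the vertex algebra $V$ is isomorphic to $L_{-2}(\mathfrak{so}_8)$, $L_{-3}(\mathfrak{e}_6)$ and $L_{-4}(\mathfrak{e}_7)$ respectively. The current $J$ corresponds to a minuscule coweight.
\end{theorem}

\begin{proof}
In these cases $\iota=2\nu$, and $V'$ is the $\beta\gamma$-system of rank $\nu$. Grade $V$ by $L_0+J_0$. By (\ref{wedge}) we have $L_0+J_0\geq|J_0|$. So the grading is non-negative, its degree $0$ part is $\C$, and its degree $1$ part is
\[
\mathfrak{a}=V_{0,1}\oplus V_{1,0}\oplus V_{2,-1}.
\]
The first two summands are $R$ and $\g\oplus\C J$. The isomorphism $\sigma^2V\cong\HH^n$ identifies the third with $H^n(Z,\cO(-\iota-1))=R^*$. The $(0)$- and $(1)$-products make $\mathfrak{a}$ a Lie algebra with an invariant form.

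The eigenvalues of $h$ on $R$ and $R^*$ are $0,\pm1$, and each eigenspace for $1$ has dimension $\nu$. A vector $a$ in one of these two eigenspaces commutes with $\g_1\oplus\g_2$, so $ae^{-1/2}\in\Red V=V'$. The vectors from $R$ give the $\nu$ linear coordinates on $X'$. Those from $R^*$ give $\nu$ independent elements of charge $-1$ and reduced weight $1$, which must span the momenta. This has two consequences. First, the subalgebra generated by $\mathfrak{a}$ has reduction $V'$, so it equals $V$ by Lemma \ref{negative}a. Second, $[R,R^*]\neq0$.

The form is nondegenerate on $\g\oplus\C J$, so the bracket of $R$ with $R^*$ is determined by invariance from the pairing of $R$ with $R^*$. This pairing is therefore nonzero, and it is unique up to rescaling $R^*$. Now let $\tilde\g$ be $\mathfrak{so}_8$, $\mathfrak{e}_6$ or $\mathfrak{e}_7$. A minuscule coweight $\varpi$ grades it as $R\oplus(\g\oplus\C\varpi)\oplus R^*$, with $(\varpi|\varpi)=1,\frac43,\frac32$ respectively. By (\ref{table}) we have $k(\varpi|\varpi)=-\nu$ in each case. Hence $\mathfrak{a}$ with its form is isomorphic to $\tilde\g$ with the form $k(\,|\,)$. As $V$ is simple and generated by $\mathfrak{a}$, it is $L_k(\tilde\g)$.
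\end{proof}

\begin{example} \label{pure}
{\bf Ten-dimensional pure spinors.}
For $Z=S_5$, Theorems \ref{first} and \ref{hidden} give
\[
\HH^0\cong L_{-3}(\mathfrak{e}_6),\qquad\HH^3\cong\HH^7\cong\sigma\HH^0,\qquad\HH^{10}\cong\sigma^2\HH^0
\]
and no other cohomology. Combining the flow with the Chevalley involution of $\mathfrak{e}_6$ yields bijections
\[
\HH^0_{l,j}\cong\HH^3_{\,l+j+2,\,-j-4}.
\]
This is the correspondence conjectured in \cite{AABN}. If affine $\mathfrak{e}_6$ is made to act through $\sigma^{-1}$, then $\HH^3$ is the simple vacuum module, and $\HH^0$ is the simple module whose highest weight is $-3$ times a minuscule weight. These are the two modules proposed in \cite{ELS}. Their characters are given by Corollary \ref{characters} with $c_u=u+1$.

The generators of $\HH^3$ and $\HH^7$ have weight $2$ and charge $-4$. As a check, Bott's theorem shows that only two irreducible constituents of $\mathrm{gr}\,\D_{2,-4}$ have cohomology. They lie in $\Sym^2T_Z(-4)$ and $\Sym^2\Omega^1_Z(-4)$, and each contributes one dimension, in degrees $3$ and $7$.
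\end{example}

\begin{example}
{\bf The exceptional cones.}
For $Z=\OP$ the nonzero groups are
\[
\HH^0\cong L_{-4}(\mathfrak{e}_7),\qquad\HH^5\cong\HH^{11}\cong\sigma\HH^0,\qquad\HH^{16}\cong\sigma^2\HH^0 .
\]
For $Z=\Fr$, Theorem \ref{second} shows that the cohomology is nonzero exactly in degrees $0,1,9,10,17,18,26,27$.
\end{example}

\begin{example}
{\bf Pure spinors in higher dimensions.}
For pure spinors in dimension $2m$, the group $\HH^i$ is nonzero if and only if $i$ is a sum of distinct positive members of the sequence $2m-3,\,2m-7,\,2m-11,\ldots$, the empty sum included. In dimension $12$ the degrees are $0,1,5,6,9,10,14,15$. In dimension $14$ they are $0,3,7,10,11,14,18,21$, and each group is a simple $V$-module.
\end{example}

\titleformat{\section}[block]{\sc\large\filcenter}{Appendix \S\thesection.}{.5em}{}
\appendix

\section{Spectral Flow} \label{app.flow}

Let $A$ be a vertex superalgebra with an even current $J$ of level $-\nu\neq0$, graded by the integer eigenvalues of $J_0$. Modules carry a compatible translation operator $\dd$.

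\begin{subsec}
{\bf The modules $\sigma^uN$.}
For an $A$-module $N$ and $u\in\mathbb{Z}$, the module $\sigma^uN$ is the same vector space with fields $Y(\Lambda_u(z)a,z)$, where
\[
\Lambda_u(z)=z^{uJ_0}\exp\bigg(-u\sum_{i\geq1}\frac{(-z)^{-i}}{i}J_{(i)}\bigg).
\]
We have $\sigma^u\sigma^v=\sigma^{u+v}$, and fields that commute with $J$ are unchanged.~\cite{Li2} If $A$ has a conformal vector with $L_1J=\iota$, the operators $\dd$, $J_0$, $L_0$ are replaced by
\begin{equation} \label{flowed}
\dd+uJ_{(-1)},\qquad J_0-u\nu,\qquad L_0+uJ_0+\tfrac12u(\iota-u\nu).
\end{equation}
A vector $v\in N$ is called a \emph{flow element of order $u$} if $\dd v=uJ_{(-1)}v$.
\end{subsec}

\begin{lemma} \label{flow}
(a) A flow element $v$ of order $u$ defines a homomorphism of $A$-modules
\[
m_v:\sigma^uA\to N,\qquad m_v(a)=Y(\Lambda_{-u}(z)a,z)v\big|_{z=0}
\]
with $m_v(\mathbf{1})=v$. It has charge $-u\nu$ and weight $u(\iota-u\nu)/2$, and is killed by the non-negative modes of every field that commutes with $J$.

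(b) Let a Lie algebra act on $N$, preserving the gradings and commuting with $\dd$ and $J$. Suppose that in charge $-u\nu$ there are no vectors of weight $l-1$, and the invariants of weights $l$ and $l+1$ have the same finite dimension. Then the invariants of weight $l$ and this charge are flow elements of order $u$.

(c) If $\eta\in A$ is a flow element of order $1$ and parity $p$, and $p+\nu$ is odd, then $m_\eta^2=0$.
\end{lemma}

\begin{proof}
(a) In $\sigma^{-u}N$ the vector $v$ is killed by the translation operator. The relation $[\dd,a_{(i)}]=-ia_{(i-1)}$ and descending induction give $a_{(i)}v=0$ in that module for all $i\geq0$. Hence $a\mapsto a_{(-1)}v$ is a homomorphism $A\to\sigma^{-u}N$.~\cite{Li1} The other claims follow from (\ref{flowed}).

(b) For such an invariant $v$ we have $J_{(1)}v=0$ and $J_{(1)}J_{(-1)}v=-\nu v$. So $J_{(-1)}$ maps the invariants of weight $l$ bijectively onto those of weight $l+1$. Write $\dd v=J_{(-1)}v'$. Applying $J_{(1)}$ gives $J_0v=-\nu v'$, that is, $v'=uv$.

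(c) By (a), $Y(\eta,z)\eta=z^{-\nu}(m_\eta(\eta)+O(z))$. Skew-symmetry gives $m_\eta(\eta)=(-1)^{p+\nu}m_\eta(\eta)$. So the homomorphism $m_\eta^2:\sigma^2A\to A$ kills the generator $\mathbf{1}$.
\end{proof}

\section{Inverting a Root Current} \label{app.red}

Let $V$ be a conformal vertex algebra that contains $J$ and, commuting with it, the currents of $\g$ at level $k$. We keep the notation $e,h,f,\g_i$ of \S\ref{cones}, and put
\[
E=e_{(-1)},\qquad\Delta=L_0-\tfrac12h_{(0)} .
\]

\begin{defn} \label{admissible}
A $V$-module is \emph{admissible} if $J_0$, $L_0$ and $h_{(0)}$ are diagonalizable, $h_{(0)}$ has integer eigenvalues, and both $L_0$ and $\Delta$ are bounded below in each charge. We assume that $V$ itself is admissible.
\end{defn}

\begin{subsec}
{\bf Localization and reduction.}
For an admissible module $N$, put
\[
\wh{N}=\C[E^{\pm1/2}]\otimes_{\C[E]}N .
\]
The modes $e_{(i)}$ with $i\geq0$ lower $\Delta$, so by the commutator formula $\mathrm{ad}\,E$ is nilpotent on each field $a(z)$. The fields therefore extend to $\wh{N}$ by
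\[
a(z)E^s=\sum_{i\geq0}\binom{s}{i}E^{s-i}(-\mathrm{ad}\,E)^ia(z).
\]
For the same reason, the binomial expansion about $E$ defines fields $e(z)^s$ for $s\in\frac12\mathbb{Z}$, and all these fields are mutually local. By the Reconstruction Theorem, $\wh{V}$ is a vertex algebra with $\wh{N}$ as a module. The same applies to any admissible vertex superalgebra that receives a homomorphism from $V$. This is the localization of \cite[\S3]{MSV}, performed with the grading $\Delta$, for which $e$ has degree zero.

Let $\F\subset\wh{V}$ be generated by $e^{\pm1/2}$, $\g_1$ and $h$. The \emph{reduction} of $N$ is
\[
\Red N=\{v\in\wh{N}:x_{(i)}v=0\text{ for all }x\in\C h\oplus\g_1\oplus\g_2,\ i\geq0\}.
\]
It is stable under $\dd$, $L_0$, the modes of $J$, and the zero modes of the centralizer of $(e,h,f)$. Reduction commutes with $\sigma$.
\end{subsec}

\begin{lemma} \label{fock}
There is a natural isomorphism $\wh{N}\cong\F\otimes\Red N$, compatible with vertex superalgebra and module structures. In particular, $\Red$ is exact.
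\end{lemma}

\begin{proof}
The fields $xe^{-1/2}$, $x\in\g_1$, form a $\beta\gamma$-system, because the bracket $\g_1\times\g_1\to\C e$ is nondegenerate. They commute with $e$ and $h$. The currents $h$ and $\phi=e^{-1}\dd e$ form a nondegenerate Heisenberg algebra, since $h_{(1)}\phi=2$ and $\phi_{(1)}\phi=0$.

The annihilation modes of these free fields lower $\Delta$, which is bounded below in each charge. So $\wh{N}$ is the tensor product of their Fock space and their common kernel $N^+$. As $\phi(z)=\dd_z\log(e(z)/E)$, the space $N^+$ is the common kernel of $x_{(i)}$ for $x\in\g_1\oplus\g_2$, $i\geq0$, and of $h_{(i)}$ for $i\geq1$. The operator $E^{1/2}$ acts invertibly on $N^+$ and raises $h_{(0)}$ by one. Therefore $N^+=\C[E^{\pm1/2}]\otimes\Red N$, and the map $a\otimes v\mapsto a_{(-1)}v$ is the required isomorphism. For a vertex superalgebra, $\Red$ is the commutant of $\F$, which gives the compatibility. Exactness follows from that of $N\mapsto\wh{N}$.
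\end{proof}

\begin{lemma} \label{strings}
Let $N_1$ and $N_2$ each be a component of fixed charge in an admissible module. Let $\mathfrak{t}$ be a toral subalgebra of the centralizer of $(e,h,f)$. Suppose that $N_1$ and $N_2$ are sums of finite-dimensional joint eigenspaces for $L_0$, $h$, $\mathfrak{t}$, and that their characters agree after a change of sign of the $\mathfrak{t}$-weights. If $\Red N_1$ has finite-dimensional eigenspaces for $L_0$, then the characters of $\Red N_1$ and $\Red N_2$ are related in the same way.
\end{lemma}

\begin{proof}
The operators $f_{(1)}$, $k-h_{(0)}$, $E$ form an $\mathfrak{sl}_2$-triple that preserves $\Delta$ and the $\mathfrak{t}$-weight. Fix these two gradings. Then $h_{(0)}$ is bounded below, because $L_0$ is. A vector killed by $E$ generates a finite-dimensional $\mathfrak{sl}_2$-module, so its $h$-weight is bounded above. Thus $E$ is injective in large $h$-weight, and the dimension of each piece of $N_i[E^{-1}]$ is the limit of the dimensions of the corresponding pieces of $N_i$. Hence the characters of $\wh{N}_1$ and $\wh{N}_2$ are related as stated.

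By Lemma \ref{fock}, the part of $\wh{N}_i$ of $h$-weight $0$ is $\F^0\otimes\Red N_i$, where $\F^0$ is the corresponding part of $\F$. The character of $\F^0$ is a power series in $q^{1/2}$ with constant term $1$. It is invariant under the change of sign, since $\g_1$ is symplectic. So it can be cancelled.
\end{proof}

\begin{lemma} \label{negative}
Suppose $k\leq-1$, and let $N$ be an admissible module on which the zero modes of $\g$ act locally finitely.

(a) The map $N\to\wh{N}$ is injective. Hence $\Red N=0$ only if $N=0$, and a homomorphism between such modules is bijective if its reduction is.

(b) Every flow element of $\wh{N}$ lies in $N$.
\end{lemma}

\begin{proof}
(a) The kernel is a submodule on which $E$ is locally nilpotent. If it is nonzero, choose in it a $\g$-highest weight vector $v$ of minimal weight for its charge. Then $f_{(1)}v=0$, and the eigenvalue of $k-h_{(0)}$ on $v$ is negative. So no power of $E$ kills $v$, a contradiction.

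(b) By Lemma \ref{flow}a, a flow element is killed by the non-negative modes of $\g$. So are its components in the decomposition $\wh{N}=N[E^{-1}]\oplus E^{1/2}N[E^{-1}]$. Let $v$ be one of them. Then $E^sv\in N$ for some positive $s\in\frac12\mathbb{Z}$, and
\[
f_{(1)}E^sv=s(k+1-s)E^{s-1}v .
\]
The coefficient is nonzero for $s>0$, so either $v\in N$ or $E^{-1/2}v\in N$. The vector $E^{-1/2}v$ has $h$-weight $-1$ and is killed by $e_{(0)}$. If it lies in $N$, local finiteness forces it to vanish.
\end{proof}

\end{document}
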